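\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\stmin}{\smallsetminus}
\DeclareMathOperator{\conj}{conj}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Quotients of real surfaces and their Seiberg--Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I prove that the quotient $X=Y/\conj$ of a compact K\"ahler surface by an
antiholomorphic involution with a fixed point has vanishing Seiberg--Witten
invariants, provided $b_2^+(X)>1$. Nothing is assumed about the topology of
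the real part.

For anti-symplectic involutions this fails. Folding knot surgeries by
Finashin's method, I show that every symplectic $4$-manifold containing a
symplectic torus of square zero with simply connected complement is the
quotient of infinitely many simply connected symplectic manifolds by
anti-symplectic involutions.
\end{abstract}
\maketitle

\section{Introduction}

\begin{thm}\label{kahler}
Let $Y$ be a compact connected K\"ahler surface with $p_g(Y)>1$, and let
$\conj$ be an antiholomorphic involution of $Y$ having a fixed point. Then all
the Seiberg--Witten invariants of $X=Y/\conj$ vanish.
\end{thm}

\begin{thm}\label{symplectic}
Let $X$ be a closed symplectic $4$-manifold containing a symplectic torus
$T_0$ with $T_0\circ T_0=0$ and $\pi_1(X\stmin T_0)=1$. Then there are
infinitely many homeomorphic, pairwise non-diffeomorphic, simply connected
symplectic $4$-manifolds, each having an anti-symplectic involution whose fixed
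set is a torus and whose quotient is diffeomorphic to $X$ as an oriented
manifold.
\end{thm}

Here a quotient carries the orientation induced from $Y$ and the usual smooth
structure of the base of a double branched covering. In the K\"ahler case
$b_2^+(X)=p_g(Y)$, so the assumption $p_g>1$ just says that the invariants do
not depend on a chamber. Theorem \ref{symplectic} applies, for instance, to the
K3 surface. If $b_2^+(X)>1$, its quotients have non-trivial invariants by
Taubes' theorem \cite{T}.

The study of the gauge-theoretic invariants of $Y/\conj$ was proposed by
Donaldson \cite{D}, and the conjecture that they vanish goes back to Akbulut
\cite{A} and Wang \cite{W1}. Theorem \ref{kahler} proves its Seiberg--Witten
form for all surfaces with real points. In particular, it covers every
simply connected quotient.

The earlier results known to me restrict either the surface or its real part.
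The quotients of many double planes and complete intersections split into
standard summands (Akbulut \cite{A}, Finashin \cite{F1}). Wang \cite{W1} proved
the vanishing for free involutions on surfaces with $K^2>0$. If the real part
has an orientable component of genus $>1$, the vanishing follows from the
adjunction inequality. See \cite{W1}, \cite{W2}, \cite{RW} for this and related
results, and \cite{CH} for the symplectic setting. The adjunction argument does
not use integrability. Theorem \ref{symplectic} shows that integrability cannot
be avoided when the real part is a torus.

\begin{rem}
I do not prove the stronger conjecture that a simply connected quotient of a
complex surface is a connected sum of standard manifolds, and I do not consider
the opposite orientation of $X$. Note also that the invariants in question are
the ordinary ones of $X$. They are different from the real Seiberg--Witten
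invariants of $(Y,\conj)$ used, for example, in \cite{M}.
\end{rem}

\subsection{Outline of the proofs}
Finashin \cite{F2} performs a surgery on a double branched covering
equivariantly and reads it in the base. He calls the result its {\it folding}.
His main observation is that a pair of knot surgeries in $Y$ folds into an
operation which knots the branch surface but preserves $X$.

Theorem \ref{symplectic} comes from applying this twice. A pair of fiber sums
folds into a single fiber sum, which produces the prescribed quotient. Then
Finashin's annulus rim-surgery varies the covering and keeps the quotient. The
tori involved are symplectic for two forms, one of which is preserved by the
involution and the other reversed. Fiber sums along tori that are symplectic
for two different forms were used, for another purpose, by McMullen and Taubes
\cite{MT}.

For Theorem \ref{kahler}, I push the K\"ahler structure down to $X$. The metric of
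$Y$ descends to a metric on $X$ with cone angle $\pi$ along the real part, and
the K\"ahler form descends up to sign. As is well known, such an edge can be
rounded at the cost of {\it positive} curvature only. Following Witten
\cite{Wi}, I perturb the monopole equations by a holomorphic $2$-form and change
the sign of one component of the spinor. This shows that a monopole cannot be
small near the real part. On the other hand, the K\"ahler form changes sign
along a meridian of the real part, and the resulting holonomy forces a monopole
to be small there.

\subsection{The quotient metric}
Let $Y$ be as in Theorem \ref{kahler}. Denote by $R$ both the fixed surface of
$\conj$ and its image in $X$. It may be disconnected and non-orientable.
Replacing a K\"ahler form $\omega$ by $\omega-\conj^*\omega$, we may assume that
$\conj^*\omega=-\omega$. Then $\conj$ is an isometry of the K\"ahler metric $g$,
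which therefore descends to $X\stmin R$.

Let $r$ be the distance from $R$. For a small $r_0<1$, the exponential map
identifies $\{r\le r_0\}\subset Y$ with a normal disc bundle of $R$, and $\conj$
acts in its fibers as $-1$. For $a\le r_0$, put $U_a=\{r\le a\}/\conj$. This is
a smooth disc bundle $\pi\colon U_a\to R$, whose fibers have polar coordinates
$(r,2\varphi)$ if $(r,\varphi)$ are those upstairs.

The normal connection gives an angular form $\psi$ on $U_{r_0}\stmin R$. It is
defined locally up to sign and has period $2\pi$ on the meridians of $R$ in $X$.
Fix a smooth metric $g_*$ on $X$ which equals $g_R+dr^2+r^2\psi^2$ on $U_{r_0}$,
where $g_R=g|_R$.

Throughout, $C$ stands for positive constants independent of the small parameter
$\e$ and of the solutions considered below.

\begin{prop}\label{metric}
For all small $\e>0$ there is a smooth metric $g_\e$ on $X$ such that $g_\e=g$
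outside $U_\e$, $C^{-1}g_*\le g_\e\le Cg_*$, and the scalar curvature satisfies
$s(g_\e)\ge-C$.
\end{prop}

\subsection{Monopoles on the quotient}\label{monopoles}
Fix a $\mathrm{Spin}^c$ structure on $X$. Clifford multiplication identifies
imaginary self-dual forms with traceless Hermitian endomorphisms of the spinor
bundle $S^+$. I scale the inner product of imaginary $2$-forms so that it
agrees with the trace form. Thus $\la\xi,\eta\ra\,\mathrm{vol}=-k\,\xi\wedge\eta$
for self-dual $\eta$, where $k>0$ is a universal constant. Put
$q(\Phi)=(\Phi\Phi^*)_0$. Then $\la\xi\Phi,\Phi\ra=\la\xi,q(\Phi)\ra$ and
$|q(\Phi)|^2=\frac12|\Phi|^4$.

The map $\theta\mapsto\conj^*\bar\theta$ is an antilinear involution on the
space of holomorphic $2$-forms. Choose $\theta\ne0$ fixed by it, and put
$\eta=i\re\theta$. This form is closed, self-dual, pointwise orthogonal to
$\omega$, and $\conj$-invariant, so it descends to $X\stmin R$. The function
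$|\eta|$ is not identically zero on $R$, because a holomorphic function
vanishing on a totally real surface vanishes identically.

Choose a smooth function $\chi_0\colon\R\to[0,1]$ equal to $1$ on
$(-\infty,\frac12]$ and to $0$ on $[\frac34,\infty)$. Put
$\chi=\chi_0(\log r/\log\e)$, extended by $1$ outside $U_{r_0}$. Then $\chi$
vanishes near $U_\e$, equals $1$ outside $U_{\sqrt\e}$, and
\begin{equation}\label{cutoff}
\int_X|d\chi|^2\le\frac{C}{(\log\e)^2}\int_\e^{\sqrt\e}\frac{dr}r
\le\frac C{|\log\e|}.
\end{equation}
By an {\it $\e$-monopole} I mean a solution, possibly reducible, of the equations
\begin{equation}\label{SW}
D_A\Phi=0,\qquad F_A^+=q(\Phi)-\chi\eta
\end{equation}
on $(X,g_\e)$. Here $A$ is a unitary connection on $\det S^+$.

Outside $U_\e$, the forms $\pm\omega$ span a parallel line subbundle of
$\Lambda^+$. Let $F_A^\perp$ be the component of $F_A^+$ orthogonal to it.

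\begin{prop}\label{witten}
After replacing $\theta$ by $-\theta$ if necessary, the integrals
$\int_X\chi^2|F_A^\perp|^2$ tend to zero as $\e\to0$, uniformly over all
$\e$-monopoles.
\end{prop}

\begin{prop}\label{hardy}
For every $\delta>0$ there are $r_1\in(0,r_0)$ and $C_\delta>0$ with the
following property. For all small $\e$ and every $\e$-monopole, there is a
closed set $G\subset R$ such that $\Area(R\stmin G)\le\delta$ and
$$
\int_{\pi^{-1}(G)\cap\{\e<r\le r_1\}}\frac{|\Phi|^2}{r^2}\le C_\delta .
$$
\end{prop}

\subsection{Proof of Theorem \ref{kahler}}\label{proof-kahler}
Choose the sign of $\theta$ as in Proposition \ref{witten}. It suffices to show
that there are no $\e$-monopoles for small $\e$. Suppose, on the contrary, that
they exist for a sequence $\e\to0$.

Take a non-empty open set $W\subset R$ and a number $m>0$ such that
$|\eta|\ge2m$ on $W$. Apply Proposition \ref{hardy} with
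$\delta=\frac12\Area(W)$, so that $\Area(G\cap W)\ge\delta$. Decreasing $r_1$,
we may assume that $|\eta|\ge m$ over $W$ for $r\le r_1$.

Fix $a\in(0,r_1)$ and put $\Omega=\pi^{-1}(G\cap W)\cap\{a\le r\le r_1\}$. If
$\sqrt\e<a$, then $\chi=1$ on $\Omega$. There the second equation in
\eqref{SW} gives $\eta=q(\Phi)^\perp-F_A^\perp$, and hence
$|\eta|\le|\Phi|^2+|F_A^\perp|$. Therefore
$$
C^{-1}m\delta\log\frac{r_1}a\ \le\ \int_\Omega\frac{|\eta|}{r^2}
\ \le\ C_\delta+\frac C{a^2}\Bigl(\int_X\chi^2|F_A^\perp|^2\Bigr)^{1/2},
$$
with $C$ independent of $a$. Letting $\e\to0$, we obtain
$C^{-1}m\delta\log(r_1/a)\le C_\delta$. This is false for small $a$.
\qed

\subsection{A real Kodaira--Thurston manifold}
Now let $X$ and $T_0$ be as in Theorem \ref{symplectic}. Let $N$ be the quotient
of $\R\times(\R/\Z)^2$ by the transformation
$$
(s,u,z)\mapsto(s+1,\ u+\tfrac12,\ z-u).
$$
This transformation commutes with $\tau(s,u,z)=(s,-u,-z)$ and preserves the forms
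$ds$, $du$ and $dz+s\,du$. So, with $x$ a coordinate on $S^1$, the manifold
$Y_0=S^1\times N$ has a symplectic form
$$
\omega_0=dx\wedge du+ds\wedge(dz+s\,du),
$$
and $\sigma=\mathrm{id}\times\tau$ is an anti-symplectic involution.

The four points with $2u=2z=0$ are permuted cyclically by the monodromy. Hence
the fixed set of $\tau$ is one circle, and that of $\sigma$ is one torus. The
coordinate $s$ presents $N/\tau$ as an orientable $S^2$-bundle over a circle.

I need two closed curves in $N$:
$$
L=\bigl\{\bigl(s,\ \tfrac s2,\ \tfrac14-\tfrac{s(s-1)}4\bigr)\bigr\},
\qquad \gamma=\{s=0,\ z=0\}.
$$
The curve $L$ is a section of the projection $s$. For $0\le s<1$ it satisfies
$2u=0$ only at $s=0$, where $z=\frac14$. Thus $L$ misses the fixed circle, and
so it is disjoint from $\tau L$. The curve $\gamma$ is $\tau$-invariant and
misses both. Since $du$ does not vanish along any of the three curves, their
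products with $S^1$ are disjoint symplectic tori of square zero.

Rescale the form $\omega_X$ of $X$ so that $T_0$ and $S^1\times L$ have equal
areas. Take the symplectic sum \cite{G} of $Y_0$ and $(X,\omega_X)$ along these
tori. At $S^1\times\tau L$, attach a copy of $(X,-\omega_X)$ by the
$\sigma$-image of the same gluing map. The result is a symplectic manifold $Y$.
The involution $\sigma$ extends to an anti-symplectic involution of $Y$ which
exchanges the two copies. Put $T=S^1\times\gamma\subset Y$.

\begin{prop}\label{sum}
The quotient $Y/\sigma$ is diffeomorphic to $X$ as an oriented manifold. Both
$Y$ and $Y\stmin T$ are simply connected.
\end{prop}

The torus $T$ covers an annulus with boundary on the branch surface, which is
the kind of membrane needed for Finashin's surgery.

\begin{prop}\label{rim}
Let $K$ be a torus knot. The manifold $Y_{K\#K}$, obtained from $Y$ by the
Fintushel--Stern surgery along $T$ with the knot $K\#K$, has a symplectic form
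and an anti-symplectic involution whose fixed set is a torus and whose quotient
is diffeomorphic to $X$ as an oriented manifold.
\end{prop}

\subsection{Proof of Theorem \ref{symplectic}}
The Euler characteristic and the signature of $Y$ are twice those of $X$. So
$b_2^+(Y)=2b_2^+(X)+1>1$, and $SW_Y\ne0$ by \cite{T}.

The knot surgery theorem (\cite{FS1}, in the form given in \cite{FS2},
Lecture 3) applies to a torus $T$ of square zero with simply connected
complement in a simply connected manifold $Y$ with $b_2^+>1$. It says that, for
any knot $J$, the manifold $Y_J$ is homeomorphic to $Y$ and
$$
SW_{Y_J}=SW_Y\cdot\Delta_J(t),\qquad t=\exp(2[T]).
$$
Here $[T]$ has infinite order, since $T$ is symplectic.

Take $J=K\#K$, where $K$ is the $(2,2n+1)$-torus knot. The extreme degrees of
$\Delta_J=\Delta_K^2$ differ by $4n$. Restrict the formula to a coset of
$\Z\cdot2[T]$ containing a basic class of $Y$. We see that $Y_J$ has two basic
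classes whose difference is $2l[T]$ for some $l\ge4n$.

The greatest divisibility of a difference of two distinct basic classes is a
finite diffeomorphism invariant. It is at least $8n$ for $Y_J$. Hence the
manifolds of Proposition \ref{rim} fall into infinitely many diffeomorphism
types.
\qed

\subsection{A generalization and a corollary}
The argument in \S\ref{proof-kahler} uses only one holomorphic $2$-form, and it
proves more than the vanishing of a count.

\begin{thm}\label{empty}
Let $Y$ be a compact connected K\"ahler surface with $p_g(Y)>0$, and let $\conj$
be an antiholomorphic involution with a fixed point. For every $\mathrm{Spin}^c$
structure on $Y/\conj$ there are a metric and a self-dual perturbation for which
the Seiberg--Witten equations have no solutions.
\end{thm}

There is also a purely topological consequence.

\begin{cor}\label{K3}
The quotient of a compact K\"ahler surface by an antiholomorphic involution is
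never orientation-preservingly homeomorphic to the K3 surface. So the
anti-symplectic involutions given by Theorem \ref{symplectic} for $X=K3$ are not
conjugate, by an orientation-preserving homeomorphism, to any real structure on
a K\"ahler surface.
\end{cor}

\begin{proof}
Such a quotient would be simply connected, so the involution would have fixed
points, and we would have $p_g=3$. By Morgan and Szab\'o \cite{MS}, the spin
structure of a homotopy K3 surface has an odd Seiberg--Witten invariant. This
contradicts Theorem \ref{kahler}.
\end{proof}

\section{Rounding the edge along the real part}

Fix a smooth function $\kappa\colon\R\to[0,1]$ equal to $0$ on
$(-\infty,\frac23]$ and to $1$ on $[1,\infty)$. Put $\kappa_\e=\kappa(r/\e)$.

\medskip
\noindent{\bf Proof of Proposition \ref{metric}.}
On the tube $\{r\le r_0\}\subset Y$, consider the connection metric $g_0$ built
from $g_R$, the Euclidean metric in the fibers and the normal connection. It is
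smooth and $\conj$-invariant, and it descends to
$$
g_0=g_R+dr^2+(r/2)^2\psi^2 \quad\text{on } U_{r_0}\stmin R.
$$
The surface $R$ is totally geodesic, being the fixed set of an isometry. Hence
the smooth tensor $h=g-g_0$ is $O(r^2)$ (see the Appendix). Its first
derivatives are then $O(r)$, and its second derivatives are bounded.

It follows that on $\{r\le\e\}\subset Y$ the tensors $\kappa_\e h$ are bounded
in $C^2$ and tend to zero in $C^0$. So the invariant metrics $g_0+\kappa_\e h$
have uniformly bounded curvature. They equal $g$ for $r\ge\e$ and $g_0$ for
$r\le2\e/3$.

Now choose a smooth non-decreasing function $v$ equal to $\frac12$ near $0$ and
to $1$ on $[\frac12,\infty)$. On $U_{2\e/3}$, replace $g_0$ by
$$
g_R+v(r/\e)^2dr^2+(r/2)^2\psi^2 .
$$
Near $R$ this equals $g_R+\frac14(dr^2+r^2\psi^2)$. So we obtain a smooth metric
$g_\e$ on $X$, and it is uniformly equivalent to $g_*$.

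Put $d\rho=v(r/\e)\,dr$ and $f=r/2$. Then $df/d\rho=1/(2v)$ is non-increasing,
so $f$ is a concave function of $\rho$. Formula \eqref{scalar} of the Appendix
gives $s(g_\e)\ge s(g_R)-\frac12f^2|d\psi|^2\ge-C$ on $U_{2\e/3}$.
\qed

\begin{lem}\label{bounds}
Every $\e$-monopole satisfies
$$
\sup|\Phi|\le C,\qquad \int_X|\nabla_A\Phi|^2\le C,\qquad \int_X|F_A|^2\le C.
$$
\end{lem}

\begin{proof}
The Weitzenb\"ock formula
\begin{equation}\label{weitz}
D_A^*D_A=\nabla_A^*\nabla_A+\tfrac14s(g_\e)+\tfrac12F_A^+
\end{equation}
and the equations \eqref{SW} give
$$
\tfrac12d^*d|\Phi|^2+|\nabla_A\Phi|^2+\tfrac14|\Phi|^4
=-\tfrac14s(g_\e)|\Phi|^2+\tfrac12\chi\la\eta\Phi,\Phi\ra\le C|\Phi|^2 .
$$
Only the lower bound on the scalar curvature is used here. The first estimate
follows by looking at a maximum point of $|\Phi|$, and the second by
integration. By \eqref{SW}, the form $F_A^+$ is uniformly bounded. The third
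estimate follows, since $\int_X(|F_A^+|^2-|F_A^-|^2)$ depends only on the
$\mathrm{Spin}^c$ structure.
\end{proof}

\section{The curvature orthogonal to the K\"ahler form}

The form $\eta$ need not extend smoothly over $R\subset X$. Nevertheless, its
pairing with the curvature is topological in the limit.

\begin{lem}\label{pairing}
There is a real number $b$, determined by the $\mathrm{Spin}^c$ structure and
$\theta$ and linear in $\theta$, such that $\int_X\chi^3\la F_A,\eta\ra\to b$ as
$\e\to0$, uniformly over all $\e$-monopoles.
\end{lem}

\begin{proof}
On the tube around $R$ in $Y$, the radial homotopy formula gives
$\eta=\pi^*(\eta|_R)+d\zeta$, where $\zeta$ is a smooth $1$-form with
$|\zeta|\le Cr$. The form $\zeta$ is $\conj$-invariant, because the radial
contraction commutes with $\conj$.

Define $\eta_\e$ to be $\pi^*(\eta|_R)+d(\kappa_\e\zeta)$ on $U_{r_0}$ and
$\eta$ elsewhere. This is a smooth closed form on $X$, and it agrees with $\eta$
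outside $U_\e$. It is uniformly bounded, since $|d\kappa_\e|\,|\zeta|\le C$. Any
two forms $\eta_\e$ differ by an exact form. Therefore
$$
b=-k\int_XF_A\wedge\eta_\e
$$
depends neither on $A$ nor on $\e$.

The form $\chi^3\eta-\eta_\e$ is uniformly bounded and is supported in
$U_{\sqrt\e}$, which has volume at most $C\e$. By Lemma \ref{bounds},
$$
\Bigl|\int_X\chi^3\la F_A,\eta\ra-b\Bigr|
=k\Bigl|\int_XF_A\wedge(\chi^3\eta-\eta_\e)\Bigr|\le C\sqrt\e .
$$
\end{proof}

\noindent{\bf Proof of Proposition \ref{witten}.}
Choose the sign of $\theta$ so that $b\ge0$.

Outside $U_\e$, let $I$ be the Clifford action of $i\omega$ on $S^+$, normalized
by $I^2=1$. It is defined locally, up to sign. It is Hermitian, and it is
parallel for every $A$ because $g$ is K\"ahler. It anticommutes with $F_A^\perp$
and commutes with $F_A^+-F_A^\perp$.

Put $\Psi=I\Phi$. This is a section of $S^+$ twisted by a flat real line bundle,
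so formula \eqref{weitz} applies to it as well. Since $D_A\Phi=0$, we obtain
$$
D_A^*D_A\Psi=I\,D_A^*D_A\Phi+\tfrac12(F_A^+I-IF_A^+)\Phi=F_A^\perp I\Phi .
$$
Using \eqref{SW} and the orthogonality of $\eta$ and $\omega$, we find
$$
\la D_A^*D_A\Psi,\Psi\ra=-\la F_A^\perp\Phi,\Phi\ra
=-\la F_A^\perp,q(\Phi)\ra=-|F_A^\perp|^2-\chi\la F_A,\eta\ra .
$$

The function $\chi$ has compact support in $X\stmin U_\e$, so integration by
parts gives
$$
0\le\int_X|D_A(\chi\Psi)|^2
=\int_X\chi^2\la D_A^*D_A\Psi,\Psi\ra+\int_X|d\chi|^2|\Psi|^2 .
$$
As $|\Psi|=|\Phi|$, this means that
$$
\int_X\chi^2|F_A^\perp|^2\le\int_X|d\chi|^2|\Phi|^2-\int_X\chi^3\la F_A,\eta\ra .
$$
By \eqref{cutoff} and Lemmas \ref{bounds} and \ref{pairing}, the right-hand side
tends uniformly to $-b\le0$.
\qed

\section{The holonomy around the real part}

For $y\in R$, let $D(y,a)$ be the fiber of $U_a$ over $y$. By Proposition
\ref{metric}, its $g_\e$-area is at most $Ca^2$ and its boundary has length at
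most $Ca$.

\begin{lem}\label{circle}
Suppose that $\e<a\le r_0$ and $\bigl|\int_{D(y,a)}F_A\bigr|\le\pi/2$. Then
every section $\Phi$ of $S^+$ satisfies
$$
\frac1{a^2}\int_{\partial D(y,a)}|\Phi|^2\le
C\int_{\partial D(y,a)}|\nabla_A\Phi|^2 .
$$
\end{lem}

\begin{proof}
Let $H\in U(2)$ be the holonomy of $S^+$ along $\partial D(y,a)$. This loop lies
in the region where $g_\e=g$, and it lifts to a path in $Y$ joining two conjugate
points. Since $\omega$ is parallel and $\conj^*\omega=-\omega$, we have
$HIH^{-1}=-I$. So $H$ exchanges the two eigenlines of $I$, and its trace is
zero.

The determinant of $H$ is the holonomy of $A$. This connection is smooth on the
whole disc, so Stokes' formula gives $\det H=e^{i\alpha}$ with
$|\alpha|\le\pi/2$. Thus the eigenvalues of $H$ are $\pm ie^{i\alpha/2}$. Their
angular distance from $1$ is at least $\pi/4$.

Split $S^+$ along the loop into the two parallel eigenline bundles of $H$, and
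expand $\Phi$ in Fourier series. If $\ell\le Ca$ is the length of the loop, this
gives $\int|\nabla_A\Phi|^2\ge(\pi/4\ell)^2\int|\Phi|^2$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{hardy}.}
Put $E(y)=\int_{D(y,r_0)}|F_A|^2$. Since $g_\e$ is uniformly equivalent to
$g_*$, Lemma \ref{bounds} and Fubini's theorem give $\int_RE\le C_1$, with $C_1$
independent of $\e$ and of the monopole. Let $G=\{y: E(y)\le C_1/\delta\}$. Then
$\Area(R\stmin G)\le\delta$.

For $y\in G$, the Cauchy--Schwarz inequality gives
$$
\Bigl|\int_{D(y,a)}F_A\Bigr|\le Ca\,(C_1/\delta)^{1/2}.
$$
Choose $r_1$ so that the right-hand side is at most $\pi/2$ for $a\le r_1$. Now
integrate the inequality of Lemma \ref{circle} over $y\in G$ and $\e<a\le r_1$.
The required integral is then bounded by $C\int_X|\nabla_A\Phi|^2$, and Lemma
\ref{bounds} completes the proof.
\qed

\section{The foldings of the fiber sums and of the knot surgeries}

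\noindent{\bf Proof of Proposition \ref{sum}.}
The image of $L$ in $N/\tau$ is a section of an orientable $S^2$-bundle over a
circle. Its exterior is a solid torus, whose meridian disc is bounded by a
meridian of the section. The quotient $Y/\sigma$ is the union of the exterior of
$T_0$ in $X$ and the product of this solid torus with $S^1$. A fiber sum matches
meridians, so this copy of $T^2\times D^2$ is attached with $\partial D^2$ going
to the meridian of $T_0$. Hence $Y/\sigma\cong X$. The orientations agree,
because the exterior of $T_0$ is a symplectic submanifold of $Y$.

The exterior of $T_0$ is simply connected. By the van Kampen theorem, attaching
its two copies kills the factor $S^1$ and the meridians and longitudes of $L$ and
$\tau L$, and adds no generators. So
$$
\pi_1(Y\stmin T)=\pi_1(N\stmin\gamma)/\la\!\la L,\tau L\ra\!\ra .
$$

The coordinates $(s,u)$ present $N$ as a circle bundle of Euler number $\pm1$
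over $\R^2/\Lambda$, where $\Lambda$ is generated by $(1,\frac12)$ and $(0,1)$.
The curves $L$ and $\gamma$ project to closed geodesics in these two classes,
which meet once. Thus the torus $\Sigma=\{u=s/2\}\subset N$ contains $L$ as a
non-separating simple curve, and it meets $\gamma$ transversely at a single
point, which is not on $L$. The punctured torus $\Sigma\stmin\gamma$ shows that
a meridian of $\gamma$ is a commutator of $L$ with another loop. This meridian
therefore dies in the quotient, and
$$
\pi_1(Y\stmin T)=\pi_1(N)/\la\!\la L,\tau L\ra\!\ra .
$$

The group $\pi_1(N)$ is nilpotent, with abelianization $\Lambda$. The classes of
$L$ and $\tau L$ are $(1,\pm\frac12)$, and they generate $\Lambda$. A perfect
nilpotent group is trivial. Hence $Y\stmin T$ is simply connected, and so is $Y$.
\qed

\medskip
\noindent{\bf Proof of Proposition \ref{rim}.}
For small $\delta$, the solid torus $V=\{|s|\le2\delta,\ |z|\le2\delta\}$ is an
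invariant neighborhood of $\gamma$ which misses $L$ and $\tau L$. Its quotient
is a ball $D^2\times[-2\delta,2\delta]$, and the branch set in it consists of
two vertical segments.

The curves $\gamma_\pm=\{s=0,\ z=\pm\delta\}$ are exchanged by $\tau$. They
cover an unknotted circle $c$ in the ball, which goes around both segments.
Replace a neighborhood of $c$ by the exterior of $K$, gluing the meridian of $K$
to the $0$-framed longitude of $c$ and the longitude of $K$ to the meridian of
$c$. Multiplied by $S^1$, this is the annulus rim-surgery of \cite{F2}.

The exterior of $c$ in the ball is a punctured solid torus, whose meridian disc
is bounded by the longitude of $c$. So the result of the replacement is a
punctured $S^3$, that is, a ball again. Thus the quotient remains $X$, and the
branch surface remains a torus.

Upstairs we have performed two knot surgeries, along $S^1\times\gamma_+$ and
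$S^1\times\gamma_-$, and the involution exchanges them. By the local computation
in \cite{F2} (the proof of Proposition 1.4 and Lemma 3.1), together they amount
to one surgery along $T$ with the knot $K\#K$.

It remains to construct the symplectic form. The surgery along
$S^1\times\gamma_+$ is a fiber sum with $S^1\times M_K$ along $S^1\times m_K$,
where $M_K$ is the $0$-surgery on $K$ and $m_K$ is a meridian. Since $K$ is
fibered, $S^1\times M_K$ has a symplectic form for which $S^1\times m_K$ is
symplectic \cite{FS1}. The torus $S^1\times\gamma_+$ is symplectic too, so the
sum can be made symplectically. At $S^1\times\gamma_-$ we use the opposite form
on $S^1\times M_K$ and the $\sigma$-image of the gluing map. The involution of
the resulting manifold is then anti-symplectic.
\qed

\section{Appendix: Metrics on a tubular neighborhood}
{\small
I recall the two standard computations used in Section 2.

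Choose coordinates $y^i$ on $R$ and a local orthonormal frame $e_a$ of its normal
bundle in $Y$. Let $(y^i,n^a)$ be the corresponding Fermi coordinates, and let
$B$ be the second fundamental form. Then
\begin{align*}
g_{ij}&=(g_R)_{ij}-2\sum_an^a\la B_{ij},e_a\ra+O(r^2),\\
g_{ia}&=\sum_bn^b\la\nabla_ie_b,e_a\ra+O(r^2),\qquad
g_{ab}=\delta_{ab}+O(r^2).
\end{align*}
The connection metric $g_0$ has the same expansions, without the term containing
$B$. So $g-g_0=O(r^2)$ if $R$ is totally geodesic.

Next, consider a circle bundle with connection form $\psi$ over a Riemannian
manifold $(Q,g_Q)$, and a positive function $f$ on $Q$. The metric
$g_Q+f^2\psi^2$ has scalar curvature
$s(g_Q)-2f^{-1}\operatorname{div}\operatorname{grad}f-\frac12f^2|d\psi|^2$. Here
the norm is the usual one, in which the product of two orthonormal covectors has
length $1$. The formula is local, so no orientability is needed. For
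$g_Q=g_R+d\rho^2$ and $f=f(\rho)$ it reads
\begin{equation}\label{scalar}
s=s(g_R)-\frac{2f''}f-\frac12f^2|d\psi|^2 .
\end{equation}
In our case $d\psi$ is the pull-back of a fixed twisted form on $R$, so its norm
is bounded.
}

\begin{thebibliography}{FS2}

\bibitem[A]{A} S.~Akbulut, {\it On quotients of complex surfaces under complex
conjugation}, J. Reine Angew. Math. {\bf 447} (1994), 83--90.

\bibitem[CH]{CH} Y.~S.~Cho, Y.~H.~Hong, {\it Seiberg--Witten invariants and
(anti-)symplectic involutions}, Glasgow Math. J. {\bf 45} (2003), 401--413.

\bibitem[D]{D} S.~K.~Donaldson, {\it Yang--Mills invariants of four-manifolds},
Geometry of low-dimensional manifolds, 1 (Durham, 1989), London Math. Soc.
Lecture Note Ser. {\bf 150} (1990), 5--40.

\bibitem[F1]{F1} S.~Finashin, {\it Rokhlin conjecture and quotients of complex
surfaces by complex conjugation}, J. Reine Angew. Math. {\bf 481} (1996), 55--71.

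\bibitem[F2]{F2} S.~Finashin, {\it Knotting of algebraic curves in complex
surfaces}, Turkish J. Math. {\bf 25} (2001), 147--158.

\bibitem[FS1]{FS1} R.~Fintushel, R.~Stern, {\it Knots, links, and $4$-manifolds},
Invent. Math. {\bf 134} (1998), 363--400.

\bibitem[FS2]{FS2} R.~Fintushel, R.~Stern, {\it Six lectures on four
$4$-manifolds}, Low dimensional topology, IAS/Park City Math. Ser. {\bf 15}
(2009), 265--315.

\bibitem[G]{G} R.~Gompf, {\it A new construction of symplectic manifolds},
Ann. of Math. {\bf 142} (1995), 527--595.

\bibitem[M]{M} J.~Miyazawa, {\it A gauge theoretic invariant of embedded surfaces
in $4$-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

\bibitem[MS]{MS} J.~Morgan, Z.~Szab\'o, {\it Homotopy K3 surfaces and mod $2$
Seiberg--Witten invariants}, Math. Res. Lett. {\bf 4} (1997), 17--21.

\bibitem[MT]{MT} C.~McMullen, C.~Taubes, {\it $4$-manifolds with inequivalent
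symplectic forms and $3$-manifolds with inequivalent fibrations}, Math. Res.
Lett. {\bf 6} (1999), 681--696.

\bibitem[RW]{RW} Y.~Ruan, S.~Wang, {\it Seiberg--Witten invariants and double
covers of $4$-manifolds}, Comm. Anal. Geom. {\bf 8} (2000), 477--515.

\bibitem[T]{T} C.~Taubes, {\it The Seiberg--Witten invariants and symplectic
forms}, Math. Res. Lett. {\bf 1} (1994), 809--822.

\bibitem[W1]{W1} S.~Wang, {\it A vanishing theorem for Seiberg--Witten
invariants}, Math. Res. Lett. {\bf 2} (1995), 305--310.

\bibitem[W2]{W2} S.~Wang, {\it Branched covers along real parts}, Proc. Amer.
Math. Soc. {\bf 125} (1997), 2803--2808.

\bibitem[Wi]{Wi} E.~Witten, {\it Monopoles and four-manifolds}, Math. Res. Lett.
{\bf 1} (1994), 769--796.

\end{thebibliography}

\end{document}
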